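\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\GL}{{\rm GL}}
\newcommand{\SL}{{\rm SL}}
\newcommand{\Irr}{{\rm Irr}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\AZ}{{\rm AZ}}
\newcommand{\WF}{{\rm WF}}
\newcommand{\MC}{{\rm MC}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\s}{\mathbf s}
\newcommand{\one}{\mathbf 1}
\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\wt}[1]{\widetilde{#1}}
\newcommand{\wh}[1]{\widehat{#1}}
\newcommand{\mca}[1]{\mathcal{#1}}

\title[The local Langlands correspondence for covers of type A]{The local Langlands correspondence for Brylinski--Deligne covers of type A}
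\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We first attach an L-parameter to every irreducible genuine representation of a Brylinski--Deligne cover of $\GL_r$, of $\SL_r$, or of any split $p$-adic group whose derived group is a product of special linear groups. The degree of the cover and the prime $p$ are arbitrary. The map has finite fibres and satisfies the usual desiderata, and we determine its image. Next, for covers of $\GL_r$, we parametrize each L-packet by projective representations of the component group. For tame covers, under a mild parity condition, we compute the commutator pairing that governs them. Finally, we deduce the wavefront set conjecture of Gao--Liu--Lo--Shahidi, with equality, for tame covers of all these groups.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $F$ be a finite extension of $\Q_p$ containing the group $\mu_n$ of $n$-th roots of unity. Let $\ol G$ be an $n$-fold Brylinski--Deligne (BD) cover \cite{BD} of a split reductive group $G$ over $F$. Weissman constructed an L-group for $\ol G$, and conjectured \cite[Conjecture 0.1]{Wei} that there is a natural finite-to-one map
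\begin{equation}\label{E:LLC}
\Irr(\ol G)\longrightarrow\Phi(\ol G),\qquad \sigma\mapsto\phi_\sigma,
\end{equation}
from irreducible genuine representations to L-parameters. Such a map is known for split tori and unramified representations \cite{Wei,GG}, and for the double cover of ${\rm Sp}_{2r}$ \cite{GS}. Le and Zhao \cite{LZ} recently constructed depth-zero supercuspidal packets for tame covers. The map \eqref{E:LLC} is needed even to state the conjecture of Gao, Liu, Lo and Shahidi \cite{GLLS} on wavefront sets,
\begin{equation}\label{E:WF}
\WF^{\rm geo}(\sigma)\leqslant d^{(n)}_{BV,G}\big(\mca O(\phi_{\AZ(\sigma)})\big),
\end{equation}
in which $\AZ$ is the Aubert--Zelevinsky involution and $d^{(n)}_{BV,G}$ is the covering Barbasch--Vogan duality.

The BD covers of $\GL_r$ depend on two integers, and two families are well understood: the Kazhdan--Patterson (KP) covers and the Savin covers. Kaplan, Lapid and Zou \cite{KLZ} classified their irreducible representations by multisegments. For KP covers, Gao, Wang and Zou \cite{GWZ} combined this with the metaplectic correspondence of Flicker and Kazhdan \cite{FK,Zou1} to define \eqref{E:LLC}, and proved that \eqref{E:WF} is an equality when $p\nmid n$. They also point out what is missing for the other covers. Unitary parabolic induction can be reducible, so multisegments no longer classify the spectrum, and the correspondence \eqref{E:LLC} has not been constructed.

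For $\SL_r$, Adams \cite{Ada} studied the characters of the $r$-fold cover. Restriction from covers of $\GL_r$ was analysed by Patel and Prasad \cite{PP} for $n=r=2$, and by Gao, Shahidi and Szpruch \cite{GSS} for principal series.

\subsection{Main results}
We say that a split group is \emph{of type A} if its derived group is a product of special linear groups.

\begin{thm}[Theorems \ref{T:prop} and \ref{T:image}]\label{T:A}
Let $\ol G$ be a BD cover of a group of type A, with $n$ and $p$ arbitrary. There is a map \eqref{E:LLC} with finite fibres, which is Weissman's map for tori and is compatible with central characters, twisting, square-integrability, temperedness and parabolic induction. Its image is exactly the set of relevant parameters.
\end{thm}

Relevance (Definition \ref{D:rel}) is a condition on the central character of the parameter in a minimal Levi subgroup through which it factors. For $\SL_r$, every discrete parameter is relevant.

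Now let $G=\GL_r$ with $r\geqslant2$, and let $\ol G$ be the cover with quadratic form $Q(y)=a\sum_iy_i^2+b\sum_{i<j}y_iy_j$. Put
\begin{equation}\label{E:inv}
q=2a-b,\qquad m=\frac n{\gcd(n,q)},\qquad e=\frac{\gcd(n,q+rb)}{\gcd(n,q+rb,bm)}.
\end{equation}
We show in \S\ref{S:par} that a relevant parameter $\phi$ gives an $r$-dimensional representation $\varphi$ of $W_F\times\SL_2(\C)$, up to twisting by $m$-th powers of characters. Its component group is
$$\mca S_\phi=\pi_0\big(Z_{\ol G^\vee}(\phi)\big)\simeq\{\eta:F^\times\to\C^\times\mid \eta^e=1,\ \varphi\otimes\eta\simeq\varphi\}.$$
Let $\Pi_\phi$ be the fibre of \eqref{E:LLC} over $\phi$, and let $(\cdot,\cdot)$ be the $n$-th Hilbert symbol, with values in $\C^\times$.

\begin{thm}[Propositions \ref{P:orbit} and \ref{P:stab}]\label{T:B}
The group $F^\times$ acts transitively on $\Pi_\phi$ by $y\cdot\sigma=\sigma\otimes(y,\det)^{bm}$. The stabilizer is the annihilator of the radical $\mca R_\phi$ of an alternating bicharacter $\kappa_\phi$ of $\mca S_\phi$. Thus $\Pi_\phi$ is a torsor under the dual of $\mca R_\phi$, and is in bijection with the irreducible projective representations of $\mca S_\phi$ with commutator $\kappa_\phi$.
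\end{thm}

It follows that unitary induction from tempered representations is always irreducible if and only if $e=1$ (Corollary \ref{C:e1}). This pins down the obstacle noted in \cite{GWZ}.

For tame covers we compute $\kappa_\phi$. Let $\ell$ be a prime dividing $n$. If $\ell\mid m$, let $r_\ell(\varphi)$ be the total dimension of those irreducible summands $\varphi_0\boxtimes S_k$ of $\varphi$ for which $\det\varphi_0$ is trivial on $\mu_\ell\subset F^\times$. Here $S_k$ is the $k$-dimensional irreducible representation of $\SL_2(\C)$. If $\ell\nmid m$, put $r_\ell(\varphi)=0$ and read $r_\ell(\varphi)/q$ as $0$. Choose a unit $u$ and a uniformizer $\varpi$ such that $(u,\varpi)$ has order $n$, and let $\zeta$ be its $\ell$-primary part. For $v=(i,j)\in\Z^2$ let $\chi_v$ be the $\ell$-primary part of the character $(u^i\varpi^j,\cdot)$.

\begin{thm}[\S\ref{S:tame}]\label{T:C}
Assume that $p\nmid n$ and that $b$ is even. The elements of $\ell$-power order in $\mca S_\phi$ have the form $\chi_v^{bm}$ with $\chi_v^{q+rb}=1$, and in Theorem \ref{T:B} one may take
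$$\kappa_\phi(\chi_v^{bm},\chi_{v'}^{bm})=\zeta^{\det(v,v')\,(b+r_\ell(\varphi)b^2/q)}.$$
The exponent is an $\ell$-adic integer.
\end{thm}

The parity of $b$ is no restriction if $n$ is odd or $\mu_{2n}\subset F$: one replaces $b$ by $b+n$, or $(n,a,b)$ by $(2n,2a,2b)$. Together, the three theorems classify $\Irr(\ol G)$ for these covers in terms of Galois data alone. The pairing really depends on $\varphi$. In Example \ref{Ex}, two parameters of one cover have the same component group, while their packets have nine elements and one element.

\begin{thm}[\S\ref{S:WF}]\label{T:D}
Let $\ol G$ be a BD cover of a group of type A such that $p$ is prime to $n/\gcd(n,Q(\alpha^\vee))$ for every root $\alpha$. Then for every $\sigma\in\Irr(\ol G)$,
$$\WF^{\rm geo}(\sigma)=\big\{d^{(n)}_{BV,G}(\mca O(\phi_{\AZ(\sigma)}))\big\}.$$
\end{thm}

The deep inputs to Theorems \ref{T:A} and \ref{T:B} are the local Langlands correspondence for $\GL_r$ and the results of \cite{FK,KLZ} for KP covers. We embed $\ol G$ in a product of KP covers and a covering torus, and restrict representations as Gelbart and Knapp \cite{GK} did for $\SL_r$. Unlike in the linear case, this embedding does not in general give a map from the dual group of the larger cover to that of $\ol G$, and the constituents of one restriction can have different parameters. We separate them by the action of a suitable abelian subgroup $\ol{Z_0}$ lying over the centre of the larger group. This extends a device of Adams \cite{Ada}; see also \cite{PP,GSS}. Theorem \ref{T:C} uses the simple types of \cite{BK,Zou2}, and Theorem \ref{T:D} uses the main theorem of \cite{GWZ}. What we do not prove is listed in \S\ref{S:rem}.

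\section{Covers of type A and their parameters}

\subsection{Notation}
Fix a faithful character $\epsilon$ of $\mu_n$. Representations of covers are smooth and $\epsilon$-genuine, and $\ol U$ is the preimage of a subgroup $U$. We do not distinguish an algebraic group from its $F$-points when no confusion can arise. Put $(x,y)=\epsilon((x,y)_n)$ and $\chi_x=(x,\cdot)$. Let $\wh F$ be the group of characters of $F^\times$, viewed also as characters of $W_F$ and, through $\det$, of $\GL_r(F)$. Write $[k]$ for $k$-torsion. With $H=F^\times/F^{\times n}$, the map $x\mapsto\chi_x$ is an isomorphism $H\to\wh F[n]$. Since $\mu_n\subset F$,
\begin{equation}\label{E:H}
H[k]=H^{n/\gcd(n,k)}\qquad(k\in\Z).
\end{equation}
In particular $H$ is a projective $\Z/n$-module.

Let $G$ be of type A, with split maximal torus $T$ and cocharacter lattice $Y$. The cover $\ol G$ has a Weyl-invariant quadratic form $Q$ on $Y$, with bilinear form $B$. One has $B(\alpha^\vee,y)=Q(\alpha^\vee)\langle\alpha,y\rangle$, and the commutator on $\ol T$ is
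\begin{equation}\label{E:comm}
[y(x),y'(x')]=(x,x')^{B(y,y')}.
\end{equation}
As $G_{\rm der}$ is simply connected, $Q$ determines $\ol G$ up to isomorphism \cite{BD}, \cite[\S2]{GG}. Put
$$n_\alpha=n/\gcd(n,Q(\alpha^\vee)),\qquad Y^\sharp=\{y\in Y: B(y,Y)\subset n\Z\}.$$

\subsection{The ambient cover}\label{S:amb}
Write $G_{\rm der}=\prod_j\SL_{r_j}$ and $D=G/G_{\rm der}$. Extending the standard representation of each factor to $G$ gives an embedding
$$G\subset G'=\prod_j\GL_{r_j}\times D,$$
which we fix. For $\GL_r$ it is $g\mapsto(g,\det g)$, and for $\SL_r$ it is the inclusion. Let $T'\supset T$ be the maximal torus of $G'$, with cocharacter lattice $Y'$. Let $Z'$ be the centre of $G'$, with cocharacter lattice $Y_Z$. The quotient $C=G'/G$ is a split torus.

Let $q_j$ and $m_j$ be the values of $Q(\alpha^\vee)$ and $n_\alpha$ on the $j$-th factor. Put $Q_j(y)=-q_j\sum_{i<k}y_iy_k$ on $\Z^{r_j}$. The form $Q-\sum_jQ_j$ on $Y$ is Weyl-invariant and vanishes on coroots, so it comes from a form $Q_D$ for $D$. Let $\ol{G'}$ be the product, over $\mu_n$, of the covers with forms $Q_j$ and $Q_D$. We identify $\ol G$ with the restriction of $\ol{G'}$ to $G$, and write $B$ also for the bilinear form on $Y'$.

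The $j$-th factor of $\ol{G'}$ is defined by the $(-q_j)$-th power of the KP cocycle with twisting parameter $c=0$ \cite{KP,BLS}. Its genuine representations are therefore those of the KP cover of degree $m_j$, for a suitable faithful character of $\mu_{m_j}$. Let $\s$ be the section that gives this cocycle.

We use three lattices in $Y'$:
$$Y^{(m)}=\bigoplus_jm_j\Z^{r_j},\qquad \Lambda=Y^\sharp+Y'^\sharp,\qquad \wh Y=Y^{(m)}+Y_Z.$$
The lattice $\wh Y$ consists of the $y$ with $B(y,\alpha^\vee)\in n\Z$ for all $\alpha$. Hence $Y^{(m)}\subset\Lambda\subset\wh Y$. Setting $Y_0=\Lambda\cap Y_Z$, we get
\begin{equation}\label{E:Lam}
Y^\sharp\subset\Lambda=Y^{(m)}+Y_0,\qquad B(\Lambda,\Lambda+Y)\subset n\Z.
\end{equation}
Let $T^{(m)}$, $T_\Lambda$ and $Z_0$ be the images in $T'$ of $Y^{(m)}\otimes F^\times$, $\Lambda\otimes F^\times$ and $Y_0\otimes F^\times$. Then:
\begin{itemize}
\item $\ol{T_\Lambda}$ is abelian and commutes with $\ol T$, by \eqref{E:comm} and \eqref{E:Lam}.
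\item $\ol{Z_0}$ commutes with $\ol G$. Indeed, for $z\in Z_0$ the commutator $[z,\cdot]$ is a character of $G$ that is trivial on $T$.
\item $\ol{Z_0}$ contains $Z(\ol{G'})$. Indeed, as $H$ is projective, $Z(\ol{G'})$ lies over the image of $(Y_Z\cap Y'^\sharp)\otimes F^\times$.
\item $\s$ is a splitting over $T^{(m)}$, and $\s(\alpha^\vee(x^{n_\alpha}))$ is the canonical element $\ol h_\alpha(x^{n_\alpha})$.
\end{itemize}
Fix a unitary genuine character $\ol\chi$ of $\ol{T_\Lambda}$ that is trivial on $\s(T^{(m)})$.

\subsection{L-parameters}
Let $M$ be a standard Levi subgroup of $G$. The dual group $\ol M^\vee$ has character lattice $Y^\sharp$ and roots $n_\alpha\alpha^\vee$, for $\alpha$ a root of $M$. It is the Langlands dual of a split group $M^\sharp$ with maximal torus $T^\sharp=Y^\sharp\otimes F^\times$. Let $\iota:T^\sharp\to T$ be the natural isogeny. The centre of $\ol T$ lies over $\iota(T^\sharp)$.

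A genuine character of $Z(\ol T)$ that is trivial on all $\ol h_\alpha(x^{n_\alpha})$ defines an isomorphism ${}^L\ol M\simeq\ol M^\vee\times W_F$, and changing the character changes this isomorphism by the corresponding element of $\Hom(W_F,Z(\ol G^\vee))$; see \cite{Wei} and \cite[\S6]{GG}. We use the restriction of $\ol\chi$. Thus $\Phi(\ol M)$ is the set of L-parameters $W_F\times\SL_2(\C)\to\ol M^\vee$ of $M^\sharp$. Each $\phi\in\Phi(\ol M)$ defines a character $\omega_\phi$ of $Z(M^\sharp)(F)$ \cite[\S10.1]{Bor}.

\begin{dfn}\label{D:rel}
A parameter is \emph{relevant} if it comes from a discrete parameter $\phi\in\Phi(\ol M)$ of a Levi subgroup such that $\omega_\phi$ is trivial on the kernel of $\iota:Z(M^\sharp)(F)\to T$.
\end{dfn}

For discrete parameters this is the vanishing of Weissman's obstruction, studied by Shi and Zhao \cite{SZ}. If $G=\SL_r$, then $G^\sharp=\SL_r/\mu_{\gcd(m,r)}$ with $m=n_\alpha$, and $\iota$ is induced by $t\mapsto t^m$. This is injective on the centre, so all discrete parameters are relevant.

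Write $M=G\cap M'$, where $M'=M_{\GL}\times D$ and $M_{\GL}$ is a Levi subgroup of $\prod_j\GL_{r_j}$. Let $\one_j=(1,\dots,1)\in\Z^{r_j}$. The complex group with character lattice $\wh Y$ and the same roots as $\ol M^\vee$ is
$$\wh M=\{(g,\gamma)\in M_{\GL}^\vee\times\Hom(Y_Z,\C^\times):\ \det g_j=\gamma(\one_j)^{m_j}\text{ for all }j\}.$$
The inclusion $Y^\sharp\subset\wh Y$ gives a surjection $\pr:\wh M\to\ol M^\vee$ with central kernel. A parameter into $\wh M$ is a pair $(\varphi,\xi)$, where $\varphi=(\varphi_j)$ is a parameter of $M_{\GL}$ and $\xi$ is a character of $Z'$ with $\xi(\one_j(x^{m_j}))=\det\varphi_j(x)$. Borrowing a word from \cite{FK}, we call $\varphi$, or the pair, \emph{metic} if every irreducible summand of every $\varphi_j$ has determinant trivial on $\mu_{m_j}$.

\subsection{Kazhdan--Patterson covers}
We recall two results on the KP cover of $\GL_r$ of degree $m$ with $c=0$. Neither has a condition on $p$. Two representations are \emph{weakly equivalent} if they differ by a twist from $\wh F[m]$.
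\begin{itemize}
\item (\cite[\S26]{FK}, \cite[\S3]{Zou1}.) For each genuine character $\omega$ of the centre, there is a bijection $\MC$ from the essentially square-integrable representations with central character $\omega$ onto those of $\GL_r(F)$ with central character $z\mapsto\omega(\s(z^m))$. It is defined by a character identity, and $\MC(\pi\chi)=\MC(\pi)\chi^m$. Its fibres, as $\omega$ varies, are the weak equivalence classes.
\item (\cite{KLZ}, \cite[\S\S2--3]{Zou1}.) The irreducible representations of a Levi subgroup are classified by weak equivalence classes on the blocks, together with a character of the centre of the whole cover that is compatible with them on the elements $\s(z^m)$. Parabolic induction of an irreducible tempered representation is irreducible. Hence the irreducible representations of the cover are classified, as Langlands quotients, by a multiset of weak equivalence classes of essentially square-integrable representations and a compatible central character.
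\end{itemize}
Combine these with the local Langlands correspondence for general linear groups, as in \cite[\S6.2]{GWZ}, and with the Stone--von Neumann theorem for $\ol D$. We obtain the following statement, in which $t^m$ means $(t_j^{m_j})_j$.

\begin{prop}\label{P:KP}
There is a bijection $\pi\mapsto(\varphi_\pi,\omega_\pi)$ from $\Irr(\ol{M'})$ onto the set of pairs consisting of a metic parameter $\varphi$ of $M_{\GL}$ and a genuine character $\omega$ of $Z(\ol{G'})$ with $\omega(\s(\one_j(x^{m_j})))=\det\varphi_j(x)$ for all $j$. It has these properties.
\begin{enumerate}
\item $Z(\ol{G'})$ acts on $\pi$ by $\omega_\pi$. For $t\in Z(M_{\GL})$, the element $\s(t^m)$ acts by $\omega_{\varphi_\pi}(t)$.
\item Twisting $\pi$ by a character $\chi$ of $M'$ twists $\varphi_\pi$ by the character of $M_{\GL}$ given on the torus by $t\mapsto\chi(t^m)$.
\item $\pi$ is essentially square-integrable if and only if $\varphi_\pi$ is discrete. It is tempered if and only if $\varphi_\pi$ is bounded and $\omega_\pi$ is unitary.
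\item Irreducible tempered representations induce irreducibly. Tempered induction and the passage to a Langlands quotient preserve $(\varphi_\pi,\omega_\pi)$.
\end{enumerate}
\end{prop}

\section{The local Langlands correspondence}

\subsection{Construction}
The group $\ol M\,\ol{Z_0}$ is open and normal in $\ol{M'}$, with finite abelian quotient, and $\ol{Z_0}$ is central in it. For $\pi\in\Irr(\ol{M'})$ and a character $\omega$ of $\ol{Z_0}$, let $\pi[\omega]$ be the $\omega$-eigenspace of $\pi$. It is a finite direct sum of irreducible representations of $\ol M$. We call $(\pi,\omega)$ a \emph{pair} if $\omega$ extends $\omega_\pi$. A character $\chi$ of $C=M'/M$ acts on pairs by $(\pi,\omega)\mapsto(\pi\chi,\omega\chi)$.

\begin{lm}\label{L:pair}
For every pair, $\pi[\omega]\neq0$. Every $\sigma\in\Irr(\ol M)$ occurs in $\pi[\omega]$ for some pair, and this pair is unique up to characters of $C$.
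\end{lm}

\begin{proof}
The commutator pairing of $T'$ with $\ol{Z_0}$ has kernel $Z(\ol{G'})$ in $\ol{Z_0}$. So conjugation by $T'$ is transitive on the extensions of $\omega_\pi$ to $\ol{Z_0}$, and they all occur in $\pi$.

Extend $\sigma$ to $\ol M\,\ol{Z_0}$ by a character $\omega$ of $\ol{Z_0}$. Two such extensions differ by a character of $MZ_0/M$, which extends to $C$. By Clifford theory \cite[\S2]{GK}, the extension lies in an irreducible $\pi$, unique up to characters of $M'/MZ_0$.
\end{proof}

Given a pair, extend the character $\omega\ol\chi^{-1}$ of $Z_0$ to a character $\xi$ of $Z'$. Since $\ol\chi$ is trivial on $\s(T^{(m)})$, we obtain a metic parameter $(\varphi_\pi,\xi)$ into $\wh M$. Conversely, by Proposition \ref{P:KP}, every metic $(\varphi,\xi)$ comes from a unique pair, with $\omega=\ol\chi\cdot\xi|_{Z_0}$. For $\sigma\subset\pi[\omega]$ we define
\begin{equation}\label{E:def}
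\phi_\sigma=\pr\circ(\varphi_\pi,\xi)\in\Phi(\ol M).
\end{equation}

\begin{lm}\label{L:well}
The parameter $\phi_\sigma$ depends only on $\sigma$. As a map into ${}^L\ol M$, it is also independent of $\ol\chi$.
\end{lm}

\begin{proof}
Homomorphisms $W_F\to Z(\wh M)$ correspond to characters of $\wh Y\otimes F^\times$ that are trivial on the coroots $n_\alpha\alpha^\vee$. Such a homomorphism is killed by $\pr$ if the character is trivial on $Y^\sharp\otimes F^\times$.

Changing the extension $\xi$ multiplies $(\varphi_\pi,\xi)$ by a character that is trivial on $Y^{(m)}$ and on $Y_0$, hence on $Y^\sharp$ by \eqref{E:Lam}. Twisting the pair by a character $\chi$ of $C$ multiplies it by the pull-back of $\chi$ to $\wh Y\otimes F^\times$, by Proposition \ref{P:KP}(2). This is trivial on $Y^\sharp\subset Y$. So the first claim follows from Lemma \ref{L:pair}.

Replacing $\ol\chi$ by $\ol\chi\delta$ multiplies $\phi_\sigma$ by $(\delta\circ\iota)^{-1}$, and multiplies the splitting of the L-group by $\delta\circ\iota$.
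\end{proof}

\subsection{Properties}

\begin{thm}\label{T:prop}
The maps $\Irr(\ol M)\to\Phi(\ol M)$ defined by \eqref{E:def} have finite fibres and satisfy the following.
\begin{enumerate}
\item If $z\in Z(M^\sharp)(F)$ and $\ol z$ lies over $\iota(z)$, then $\sigma(\ol z)=\ol\chi(\ol z)\,\omega_{\phi_\sigma}(z)$. In particular, for $M=T$ the map is Weissman's correspondence for tori.
\item Twisting $\sigma$ by a character $\chi$ of $M$ twists $\phi_\sigma$ by the homomorphism $W_F\to Z(\ol M^\vee)$ attached to $\chi\circ\iota$.
\item $\sigma$ is essentially square-integrable if and only if $\phi_\sigma$ is discrete. It is tempered if and only if $\phi_\sigma$ is bounded.
\item Let $M_1\subset M$ be a Levi subgroup and $\sigma_1\in\Irr(\ol{M_1})$. Suppose that $\sigma_1$ is tempered and $\sigma$ is a constituent of its parabolic induction, or that this induction is a standard module with Langlands quotient $\sigma$. Then $\phi_\sigma$ is the image of $\phi_{\sigma_1}$.
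\end{enumerate}
\end{thm}

\begin{proof}
Two lifts of $\phi$ to $\wh M$ differ, up to conjugacy, by a character of $(\wh Y/Y^\sharp)\otimes F^\times$. The map $\wh Y/Y^\sharp\to Y'/Y$ has finite kernel and cokernel, so the characters of $C$ give a subgroup of finite index among these. Hence only finitely many pairs, modulo twisting, lie over $\phi$. Each contributes finitely many $\sigma$.

(1) Write the image of $z$ in $\Lambda\otimes F^\times$ as $tz_0$. Here $z_0\in Y_0\otimes F^\times$, and $t$ lies in $Y^{(m)}\otimes F^\times$, the diagonal torus of $M_{\GL}$. The roots of $M^\sharp$ are trivial on $z$ and $z_0$, so $t$ is central in $M_{\GL}$. By functoriality, $\omega_{\phi_\sigma}(z)=\omega_{\varphi_\pi}(t)\xi(z_0)$. We may take $\ol z=\s(t^m)\ol{z_0}$. By Proposition \ref{P:KP}(1), it acts on $\pi[\omega]$ by
$$\omega_{\varphi_\pi}(t)\,\ol\chi(\ol{z_0})\,\xi(z_0)=\ol\chi(\ol z)\,\omega_{\phi_\sigma}(z).$$

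(2) Extend $\chi$ to $M'$, and twist the pair by the extension.

(3) Passing to a subgroup of finite index does not affect the growth of matrix coefficients. So $\sigma$ is essentially square-integrable if and only if $\pi$ is. Also $\phi_\sigma$ and $\varphi_\pi$ have the same image in the adjoint group, so one is discrete if and only if the other is.

If $\sigma$ is tempered, choose $\omega$ and $\xi$ unitary. Then $\pi$ is tempered, and $\phi_\sigma$ is bounded. Conversely, suppose $\phi_\sigma$ is bounded. The identity component of $\ker\pr$ is the image of the dual torus of $C$. So $(\varphi_\pi,\xi)$ becomes bounded after a twist by a positive real character of $C$. Then $\pi$ is tempered, and so is $\sigma$.

(4) Let $\sigma_1\subset\pi_1[\omega]$. Parabolic induction commutes with restriction to $\ol M$ and with taking the $\omega$-eigenspace. If $\sigma_1$ is tempered, we may take $\pi_1$ tempered. Its induction $\pi$ is then irreducible, and $\sigma\subset\pi[\omega]$.

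In the other case the induction of $\pi_1$ is a standard module; let $\pi$ be its Langlands quotient. A Langlands quotient is the image of the long intertwining operator \cite{BJ}, and this operator commutes with restriction. So again $\sigma\subset\pi[\omega]$. In both cases Proposition \ref{P:KP}(4) finishes the proof.
\end{proof}

\subsection{The image}
We need a lifting lemma for linear groups.

\begin{lm}\label{L:lift}
Let $f:G_1\to G_2$ be a homomorphism of split connected reductive groups, with central kernel and with image containing the derived group. Let $\phi$ be a parameter of $G_1$, and let $\omega$ be a character of $Z(G_2)(F)$ with $\omega\circ f=\omega_\phi$. Then $\phi$ lifts to a parameter of $G_2$ with central character $\omega$.
\end{lm}

\begin{proof}
First suppose that $f$ is injective and $Z(G_2)$ is a torus. A lift exists by \cite{Lab}, and its central character extends $\omega_\phi$; this is the definition of $\omega_\phi$. Twisting by characters of $(G_2/G_1)(F)$ produces every extension.

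In general, after enlarging $G_2$ and extending $\omega$, we may assume that $Z_2=Z(G_2)$ is a split torus. Embed $Z(G_1)$ in a split torus $Z_1$, and put $G_3=(G_1\times Z_2\times Z_1)/Z(G_1)$. Then $G_1\subset G_3$, the centre of $G_3$ is $Z_2\times Z_1$, and $G_3/Z_1=G_2$. By the first case, $\phi$ lifts to $G_3$ with central character $\omega\boxtimes1$. This lift takes values in the kernel of $G_3^\vee\to Z_1^\vee$, which is $G_2^\vee$.
\end{proof}

\begin{thm}\label{T:image}
For $\phi\in\Phi(\ol G)$ the following are equivalent:
\begin{enumerate}
\item $\phi=\phi_\sigma$ for some $\sigma\in\Irr(\ol G)$;
\item $\phi$ has a metic lift to $\wh G$;
\item $\phi$ is relevant.
\end{enumerate}
\end{thm}

\begin{proof}
The equivalence of (1) and (2) follows from the construction and Lemma \ref{L:pair}.

Assume (2). Up to conjugacy, $\phi$ is a discrete parameter of some $\ol M$, and the metic lift factors through $\wh M$. So $\phi$ is the parameter of a representation of $\ol M$. By Theorem \ref{T:prop}(1), $\omega_\phi(z)$ depends only on $\iota(z)$. This is (3).

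Assume (3), with $\phi$ discrete for $\ol M$. Then $\omega_\phi=\lambda\circ\iota$ for a character $\lambda$ of the closed subgroup $\iota(Z(M^\sharp)(F))$ of $T'$. Extend $\lambda$ to $T'$. Let $M_2$ be the split group with dual $\wh M$. Its maximal torus $\wh Y\otimes F^\times$ maps to $T'$; let $\omega$ be the pull-back of $\lambda$ to $Z(M_2)(F)$.

Lemma \ref{L:lift}, applied to $M^\sharp\to M_2$, gives a lift $(\varphi,\xi)$ with $\omega_\varphi(t)=\lambda(t^m)$ for $t\in Z(M_{\GL})$. Hence each block of $\varphi_j$ has determinant trivial on $\mu_{m_j}$. The blocks are irreducible because $\phi$ is discrete, so the lift is metic.
\end{proof}

\section{L-packets for covers of $\GL_r$}
In this section $G=\GL_r$, with the notation of \eqref{E:inv}. We have $B(y,y')=q\sum_iy_iy_i'+b(\sum_iy_i)(\sum_iy_i')$. So for scalar $z$ and $g\in G$,
\begin{equation}\label{E:z}
[z,g]=(z,\det g)^{q+rb}.
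\end{equation}
Also $G'=\GL_r\times F^\times$, and the cover of $D=F^\times$ has cocycle $(x,y)^a$.

\subsection{Parameters and component groups}\label{S:par}
The lattice $Y^\sharp$ consists of the elements $y=my'+t\one$ with $bm\sum_iy_i'+(q+rb)t\in n\Z$. Therefore $\ol G^\vee=G^\dagger/K$, where
$$G^\dagger=\{(g,\gamma)\in\GL_r(\C)\times\C^\times:\det g=\gamma^m\},\qquad K=\{(\nu^{bm},\nu^{q+rb}):\nu\in\mu_n(\C)\}.$$
Note that $K\cap(\GL_r(\C)\times1)=\mu_e(\C)$. Moreover $\wh G=G^\dagger\times\C^\times$, and $\pr$ is induced by
$$(g,\gamma_1,\gamma_2)\mapsto(g\gamma_2^m,\gamma_1\gamma_2^r).$$
By Theorem \ref{T:image}, a relevant $\phi$ is thus represented by a pair $(\varphi,\xi)$ with $\varphi$ metic and $\det\varphi=\xi^m$. By \eqref{E:H}, two such pairs represent the same $\phi$ exactly when they differ by
\begin{equation}\label{E:K}
(\chi^{bm},\chi^{q+rb}),\qquad\chi\in\wh F[n].
\end{equation}

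\begin{lm}
$\mca S_\phi\simeq\{\eta\in\wh F[e]:\varphi\otimes\eta\simeq\varphi\}$.
\end{lm}

\begin{proof}
An element of $G^\dagger$ centralizes $\phi$ exactly when it conjugates $(\varphi,\xi)$ to its product with a $K$-valued character. The second component of this character is trivial, so it lies in $\wh F[e]$. This gives a surjection from $Z_{\ol G^\vee}(\phi)$ onto the stated group.

The kernel is an extension, by $Z(\ol G^\vee)$, of the connected group $Z_{\GL_r(\C)}(\varphi)/\C^\times$. An element $y\in Y^\sharp$ with $\sum_iy_i=0$ is divisible by $m$, so $Y^\sharp$ modulo the roots $m\alpha^\vee$ is torsion-free. Hence $Z(\ol G^\vee)$ is connected, and so is the kernel.
\end{proof}

By \eqref{E:H} we also have
\begin{equation}\label{E:Fe}
\wh F[e]=\{\chi_x^{bm}:x\in H[q+rb]\}.
\end{equation}

\subsection{Packets are orbits under twisting}

\begin{prop}\label{P:orbit}
The packet $\Pi_\phi$ is the set of constituents of a single $\pi[\omega]$. For any $\sigma\in\Pi_\phi$, it equals $\{\sigma\otimes\chi_y^{bm}:y\in F^\times\}$.
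\end{prop}

\begin{proof}
Write parameters into $\wh G$ as triples $(\varphi,\xi_1,\xi_2)$. Twisting by the character $(g,t)\mapsto\chi(\det g/t)$ of $C$ multiplies a triple by $(\chi^m,\chi^r,\chi^{-1})$. So we may assume $\xi_2=1$. Two metic lifts of this kind differ by \eqref{E:K}, and
$$(\chi^{bm},\chi^{q+rb},1)=(\chi^{2am},\chi^{2ar},\chi^{-2a})\cdot(1,\chi^{q(1-r)},\chi^{2a}).$$
The first factor comes from $C$. The second is the character of $Z'$ given by the commutator with an element of $G$, so it is trivial on $Z_0$. Thus the two lifts define the same pair up to twisting. This proves the first claim.

Two constituents of $\pi[\omega]$ are conjugate by an element of $G'=GD$ that fixes $\omega$, hence by some $t\in D$ that commutes with $\ol{Z_0}$. Such a $t$ commutes with $\ol{T_\Lambda}$. So conjugation by $t$ twists representations of $\ol G$ by a character that is trivial on $\iota(T^\sharp)$. Conversely, by Theorem \ref{T:prop}(2), every such twist preserves $\Pi_\phi$.

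The characters of $T$ that are trivial on $\iota(T^\sharp)$ are the commutators $[t,\cdot]$ with $t=(t_i)\in T$. By \eqref{E:comm} and \eqref{E:H}, $[t,\cdot]$ factors through $\det$ exactly when $t_i=zy_i^m$ for some $z$ and $y_i$. It then equals $\chi_z^{q+rb}\chi_y^{bm}$ with $y=\prod_iy_i$. By \eqref{E:z}, the first factor fixes every representation.
\end{proof}

\subsection{The stabilizer}\label{S:stab}
For an irreducible representation $\pi$ of a cover of a general linear group, put $X(\pi)=\{\chi\in\wh F:\pi\chi\simeq\pi\}$. For $\chi\in X(\pi)$ choose an operator $I_\chi$ with $I_\chi\pi(g)I_\chi^{-1}=\chi(g)\pi(g)$. The scalars
$$c_\pi(\chi,\chi')=I_\chi I_{\chi'}I_\chi^{-1}I_{\chi'}^{-1}$$
form an alternating bicharacter of $X(\pi)$.

We use an auxiliary cover $\wt G$ of $\GL_r$, with the same $q$ and with $b$ replaced by $b_1$. There are two choices:
\begin{itemize}
\item $b_1=-q$, which is the KP cover of \S\ref{S:amb};
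\item $b_1=0$, if $b$ is even. This is a Savin cover, after a change of degree and of $\epsilon$.
\end{itemize}
The integer $b_2=b-b_1$ is even, and $\ol G$ is the restriction to the graph of $\det$ of the product of $\wt G$ with the cover of $F^\times$ with cocycle $(x,y)^{b_2/2}$. So any $\sigma\in\Pi_\phi$ lies in $\pi\otimes\tau$, for irreducible representations $\pi$ and $\tau$ of the two factors. Note that $b_2m\equiv bm\pmod n$.

\begin{lm}\label{L:X}
\begin{enumerate}
\item $X(\pi)[m]=\{\chi_z^{q+rb_1}:z\in F^\times\}$, and $c_\pi(\chi,\chi_z^{q+rb_1})=\chi(z)^r$ for $\chi\in X(\pi)$.
\item For $x\in H[q+rb]$, one has $\chi_x^{b_2}\in X(\pi)$ if and only if $\varphi\otimes\chi_x^{bm}\simeq\varphi$.
\end{enumerate}
\end{lm}

\begin{proof}
(1) By \eqref{E:z} we may take $\pi(z)$ as the operator for $\chi_z^{q+rb_1}$, which gives the formula for $c_\pi$. If $b_1=0$, these characters exhaust $\wh F[m]$. If $b_1=-q$, they form $\wh F[m/d]$ with $d=\gcd(m,r-1)$, and the centre of $\wt G$ lies over $F^{\times m/d}$. In that case $\chi\in X(\pi)[m]$ satisfies $\chi^{rm/d}=1$. Since $r$ is prime to $d$, we get $\chi^{m/d}=1$.

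(2) Let $b_1=-q$. Then $\varphi$ is a twist of $\varphi_\pi$. The character $\chi_x^{rb_2}=\chi_x^{-(q+rb_1)}$ is trivial on the centre of $\wt G$, so Proposition \ref{P:KP} gives the claim.

Let $b_1=0$. Apply Proposition \ref{P:stab} below, with the KP choice of auxiliary cover, to the cover $\wt G$ itself. It has $e=1$ and $Y^\sharp=mY$. So $\pi$ is determined by its parameter $\varphi'$, which takes values in $\GL_r(\C)$. By Theorem \ref{T:prop}(2), $X(\pi)=\{\chi:\varphi'\otimes\chi^m\simeq\varphi'\}$. Now write $\pi\subset\pi_0\otimes\tau_0$, with $\pi_0$ on the KP cover. Then $\sigma\subset\pi_0\otimes\tau_1$ for a constituent $\tau_1$ of $\tau_0\otimes\tau$. Hence $\varphi$ and $\varphi'$ are both twists of $\varphi_{\pi_0}$ by $m$-th powers of characters.
\end{proof}

\begin{prop}\label{P:stab}
For either choice of $\wt G$, the formula
\begin{equation}\label{E:kappa}
\kappa_\phi(\chi_x^{bm},\chi_y^{bm})=(x,y)^{b_2}\,c_\pi(\chi_x^{b_2},\chi_y^{b_2}),\qquad x,y\in H[q+rb],
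\end{equation}
defines an alternating bicharacter of $\mca S_\phi$. Let $\mca R_\phi$ be its radical. Then $\sigma\otimes\chi_y^{bm}\simeq\sigma$ if and only if $\eta(y)=1$ for all $\eta\in\mca R_\phi$.
\end{prop}

\begin{proof}
We have $X(\tau)=\{\chi_x^{b_2}:x\in H\}$, with operators $\tau(x)$. By Clifford theory, the algebra $\End_{\ol G}(\pi\otimes\tau)$ has a basis $E_\chi=I^\pi_\chi\otimes I^\tau_{\chi^{-1}}$, indexed by $X=X(\pi)\cap X(\tau)$. The commutators of these elements are
$$c(\chi_x^{b_2},\chi_y^{b_2})=(x,y)^{b_2}c_\pi(\chi_x^{b_2},\chi_y^{b_2}).$$
Let $R$ be the radical of $c$. The $E_\chi$ with $\chi\in R$ span the centre of the algebra, whose characters index the isotypic components of $\pi\otimes\tau$. Conjugation by $\tau(t)$ twists these components by $\chi_t^{\pm b_2}$, and multiplies $E_\chi$ by $\chi(t)$. So $\sigma\otimes\chi_t^{b_2}\simeq\sigma$ if and only if $\chi(t)=1$ for all $\chi\in R$. Taking $t=y^m$, we see that the stabilizer of $\sigma$ is the annihilator of $R^m$.

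It remains to identify $R^m$. Put $X_1=X[m]$. By Lemma \ref{L:X}(1), an element of $X_1$ has the form $\chi_y^{b_2}=\chi_z^{q+rb_1}$, and
$$c(\chi_x^{b_2},\chi_y^{b_2})=(x,z)^{q+rb_1}(x,z)^{rb_2}=(x,z)^{q+rb}.$$
Here $z$ ranges over $\{z\in H:z^{q+rb_1}\in H^{b_2}\}$, whose annihilator is $H[b_2]^{q+rb_1}$. So $\chi_x^{b_2}\in X$ is orthogonal to $X_1$ exactly when $x^{q+rb}=w^{q+rb_1}$ for some $w\in H[b_2]$. Replacing $x$ by $x/w$ does not change $\chi_x^{b_2}$, and we obtain
$$X_1^\perp=X\cap\{\chi_x^{b_2}:x\in H[q+rb]\}.$$
By Lemma \ref{L:X}(2) and \eqref{E:Fe}, the map $\chi\mapsto\chi^m$ is a surjection $X_1^\perp\to\mca S_\phi$. Its kernel is $X_1\cap X_1^\perp$, so $c$ descends to $\mca S_\phi$, and this gives \eqref{E:kappa}. The radical of $c$ on $X_1^\perp$ is $X_1^\perp\cap X_1R=(X_1\cap X_1^\perp)R$. Hence $\mca R_\phi=R^m$.
\end{proof}

The irreducible projective representations of $\mca S_\phi$ with commutator $\kappa_\phi$ also form a torsor under the dual of $\mca R_\phi$. This completes the proof of Theorem \ref{T:B}.

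\begin{cor}\label{C:e1}
The following are equivalent:
\begin{enumerate}
\item $e=1$;
\item the map $\sigma\mapsto\phi_\sigma$ is injective;
\item every irreducible tempered representation of a Levi subgroup induces irreducibly to $\ol G$.
\end{enumerate}
\end{cor}

\begin{proof}
Suppose $e=1$. Then (2) follows from Theorem \ref{T:B}. Let $\Xi$ be the group of characters of $C$ that are trivial on $Z_0$. For $\chi\in\Xi$, both $(\chi^m,\chi^r,\chi^{-1})$ and $(1,\chi^r,\chi^{-1})$ are killed by $\pr$. So $\chi^m$ takes values in $\mu_e$, that is, $\chi^m=1$. By Proposition \ref{P:KP}, $\Xi$ therefore fixes every irreducible representation of every $\ol{M'}$.

Let $\sigma_1\subset\pi_1[\omega]$ with $\pi_1$ tempered on $\ol{M'}$, and let $\pi$ be the induction of $\pi_1$. The algebras $\End_{\ol M\,\ol{Z_0}}(\pi_1)$ and $\End_{\ol G\,\ol{Z_0}}(\pi)$ both have dimension $|\Xi|$. So the injection between them given by induction is an isomorphism. Hence $\sigma_1$ induces irreducibly.

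Suppose $e>1$. Since $\mu_e\subset\SL_r(\C)$, we have $e\mid r$. Let $\eta$ be unramified of order $e$, and let $\varphi$ be the sum of $r/e$ copies of $\bigoplus_{k=0}^{e-1}\eta^k$. Then $\mca S_\phi=\langle\eta\rangle$ is cyclic, so $|\Pi_\phi|=e$. The corresponding $\pi[\omega]$ is induced from a representation of $\ol T$, which is isotypic by Theorem \ref{T:prop}(1). So one unitary principal series contains all of $\Pi_\phi$, and both (2) and (3) fail.
\end{proof}

\section{The commutator pairing for tame covers}\label{S:tame}
In this section $p\nmid n$ and $b$ is even. We fix $\ell$, and use the notation $\zeta$ and $\chi_v$ of Theorem \ref{T:C}. By \eqref{E:kappa}, it suffices to compute $c_\pi$ for the Savin covers $\wt G_s$ of $\GL_s$, with invariants $q$ and $b_1=0$. For these covers the blocks of a Levi subgroup commute, and the Zelevinsky classification holds in its usual form \cite[Remark 7.6]{KLZ}. We write $\times$ for parabolic induction.

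\subsection{Cuspidal representations}
Let $\rho$ be a cuspidal representation of a tame cover of $\GL_s$. By \cite[Theorem 1.1]{Zou2} and its proof, there are the following data:
\begin{itemize}
\item a field $E\subset{\rm M}_s(F)$ with $s=h[E:F]$, residue field $k_E$ and uniformizer $\varpi_E$;
\item a compact open subgroup $J=\GL_h(\mathfrak o_E)J^1$, over which the cover splits, where $J^1$ is a normal pro-$p$ subgroup and $J/J^1\simeq\GL_h(k_E)$;
\item a type $\lambda=\lambda_0\otimes\varsigma$ of $J$, where $\lambda_0$ is a beta-extension and $\varsigma$ is a cuspidal representation of $\GL_h(k_E)$.
\end{itemize}
The representation $\rho$ is compactly induced from an irreducible representation $V$ of $\ol{E^\times J}$ that contains $\lambda$.

The space $V$ is the whole $\lambda_0|_{J^1}$-isotypic part of $\rho$. Indeed, by Mackey's formula this amounts to the vanishing of $\Hom_{J^1\cap J^g}(\lambda_0,V^g)$ for $g\notin E^\times J$. Only a pro-$p$ group is involved here, and the cover splits uniquely over it. So this is the same statement as for the linear group \cite[\S\S5.3, 6.2]{BK}.

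Let $\vartheta$ be a character of $k_E^\times$ of order $m$, composed with the determinant. Let $N(\rho)$ be the least $N\geqslant1$ with $\varsigma\otimes\vartheta^N\simeq\varsigma$. It divides $m$, and it is unchanged by twisting $\rho$.

\begin{prop}\label{P:cusp}
Let $\rho$ be a cuspidal representation of $\wt G_s$, and let $\chi_v,\chi_{v'}\in X(\rho)$. If $\ell\nmid N(\rho)$, then $c_\rho(\chi_v,\chi_{v'})=1$. If $\ell\mid N(\rho)$, then $s\det(v,v')/q$ is an $\ell$-adic integer, and
$$c_\rho(\chi_v,\chi_{v'})=\zeta^{s\det(v,v')/q}.$$
\end{prop}

\begin{proof}
Both sides are alternating and bimultiplicative on the lattice $\{v:\chi_v\in X(\rho)\}$. So we may assume that $v=(i,0)$ and $v'=(i',j')$ form a basis of it. Then $\chi=\chi_v$ is unramified and $\chi'=\chi_{v'}$ is tame. Put $N=N(\rho)$.

By the formula for commutators on a maximal torus \cite[Proposition 0.1.5]{KP}, we have
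$$[\varpi_E,k]=(\varpi_E,{\det}_Ek)_E^q\qquad(k\in\GL_h(\mathfrak o_E)),$$
where $(\cdot,\cdot)_E$ is the Hilbert symbol of $E$. This character has order $m$, and we take it as $\vartheta$. Let $V_0\subset V$ be the space of $\lambda$, and let $V_t=\varpi_E^tV_0$. Then $V_t\simeq\lambda\otimes\vartheta^{-t}$. Since $E^\times J/J$ is cyclic, $V=\bigoplus_{t\in\Z/N}V_t$, and the summands are pairwise inequivalent.

The operators $I_\chi$ and $I_{\chi'}$ preserve $V$, because both characters are trivial on $J^1$. The operator $I_\chi$ commutes with $J$. After scaling, it acts on $V_t$ by $\theta^t$, where
$$\theta=\chi(\det\varpi_E)=\zeta^{ihf(E/F)}.$$
In particular $\theta^N=1$. The operator $I_{\chi'}$ maps $V_0$ to the summand $V_t$ with $\varsigma\otimes\chi'\simeq\varsigma\otimes\vartheta^t$. Therefore
$$c_\rho(\chi,\chi')=\theta^t.$$
If $\ell\nmid N$, then $\theta=1$ and we are done.

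Suppose $\ell\mid N$. Let $\Sigma$ be the stabilizer of $\varsigma$ in the cyclic group of characters of $k_E^\times$, and denote $\ell$-primary parts by a subscript $\ell$. The subgroups of a cyclic $\ell$-group are totally ordered, and $\vartheta_\ell\notin\Sigma$. So $\Sigma_\ell\subset\langle\vartheta_\ell\rangle$, and hence $\Sigma_\ell=\langle\vartheta_\ell^N\rangle$. Since $\chi'\vartheta^{-t}\in\Sigma$, we may change $t$ modulo $N$ so that $\chi'=\vartheta_\ell^t$ on $J$.

For $x\in\mathfrak o_E^\times$ we have $(\varpi,N_{E/F}x)=(\varpi,x)_E=(\varpi_E,x)_E^{e(E/F)}$. Thus the equality $\chi'=\vartheta_\ell^t$ says that
$$qt\equiv e(E/F)j'\pmod{n\Z_\ell}.$$
As $\ell\mid m$, we have $n\Z_\ell=qm\Z_\ell$. So $e(E/F)j'/q$ lies in $\Z_\ell$ and is congruent to $t$ modulo $m\Z_\ell$. Since $\theta^m=1$, we obtain $\theta^t=\zeta^{ihf(E/F)e(E/F)j'/q}=\zeta^{sij'/q}$.
\end{proof}

\subsection{General irreducible representations}

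\begin{lm}\label{L:ind}
All representations below are irreducible representations of Savin covers.
\begin{enumerate}
\item If $\pi$ is the socle of $\pi_1\times\dots\times\pi_k$, and $\chi,\chi'\in X(\pi_i)$ for all $i$, then $c_\pi(\chi,\chi')=\prod_ic_{\pi_i}(\chi,\chi')$.
\item Let $\pi=\delta\times\delta\chi\times\dots\times\delta\chi^{k-1}$, where $\chi^k,\chi'\in X(\delta)$ and $\chi'(-1)=1$. Then $c_\pi(\chi,\chi')=c_\delta(\chi^k,\chi')$.
\end{enumerate}
\end{lm}

\begin{proof}
For a character $\chi'$ that fixes each factor, define an operator on the induced representation by
$$(I_{\chi'}f)(g)=\chi'(g)^{-1}\big({\textstyle\bigotimes_i}I^{\pi_i}_{\chi'}\big)f(g).$$
It preserves the socle, and (1) follows.

In (2), realize all the factors on the space of $\delta$, and use the same operator $I^\delta_{\chi'}$ on each. Construct $I_\chi$ in three steps. First multiply $f$ by $\chi^{-1}$, which lands in $\delta\chi^{-1}\times\delta\times\dots\times\delta\chi^{k-2}$. Then apply $I^\delta_{\chi^k}$ to the first factor, which turns it into $\delta\chi^{k-1}$. Finally apply the leading term of the standard intertwining operator that moves the first block to the end. This is an isomorphism because $\pi$ is irreducible.

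The formula for $I_{\chi'}$ makes sense on each intermediate space, and it commutes with the first step. It commutes with the third step because $\chi'$ is trivial on unipotent elements and on permutation matrices. Its commutator with the second step is $c_\delta(\chi^k,\chi')$.
\end{proof}

For an irreducible $\pi$, let $r_\ell(\pi)$ be the sum of the sizes $s$ of those $\rho$ in its cuspidal support for which $\ell\mid N(\rho)$.

\begin{prop}\label{P:Savin}
Let $\pi\in\Irr(\wt G_r)$, and let $v,v'\in2\Z^2$ with $\chi_v,\chi_{v'}\in X(\pi)$. Then $r_\ell(\pi)\det(v,v')/q$ is an $\ell$-adic integer, and
$$c_\pi(\chi_v,\chi_{v'})=\zeta^{r_\ell(\pi)\det(v,v')/q}.$$
\end{prop}

\begin{proof}
Write $\pi=Z(\mathfrak m)$, $\chi=\chi_v$ and $\chi'=\chi_{v'}$. Both characters are trivial on $-1$, and they preserve the multisegment $\mathfrak m$. Split $\mathfrak m$ into orbits under the group they generate. The segments of one orbit have the same length and the same real exponent, so they are unlinked, and the product of the corresponding $Z(\Delta)$ is irreducible. If the orbits are arranged by decreasing exponent, $\pi$ is the socle of the product of these representations. By Lemma \ref{L:ind}(1), we may assume that $\mathfrak m$ is the orbit of one segment $\Delta$.

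The pairs $(i,j)\in\Z^2$ with $\Delta\chi^i\chi'^j=\Delta$ form a lattice, which has a basis $(k_1,k')$, $(0,k_2)$ with $k_1,k_2\geqslant1$. The orbit has $k_1k_2$ elements. Put $\delta=Z(\Delta)\times\dots\times Z(\Delta)\chi'^{k_2-1}$. Applying Lemma \ref{L:ind}(2) twice, we get
$$c_\pi(\chi,\chi')=c_\delta(\chi^{k_1},\chi')=c_\delta(\chi^{k_1}\chi'^{k'},\chi')=c_{Z(\Delta)}(\chi^{k_1}\chi'^{k'},\chi'^{k_2}).$$
The last two characters fix each member $\rho$ of $\Delta$. By Lemma \ref{L:ind}(1), the right side is the product over $\rho\in\Delta$ of $c_\rho(\chi_{k_1v+k'v'},\chi_{k_2v'})$. Now use Proposition \ref{P:cusp} and the equality $\det(k_1v+k'v',k_2v')=k_1k_2\det(v,v')$.
\end{proof}

\subsection{Proof of Theorem \ref{T:C}}
The first assertion is \eqref{E:Fe}. Take $b_1=0$ in \S\ref{S:stab}, so that $\sigma\subset\pi\otimes\tau$ with $\pi$ on the Savin cover. We claim that $r_\ell(\pi)=r_\ell(\varphi)$.

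As in Lemma \ref{L:X}, write $\pi\subset\pi_0\otimes\tau_0$ with $\pi_0$ on the KP cover. Twisting $\pi_0$, we may take $\tau_0$ trivial on the principal units. The cuspidal support of $\pi$ is a constituent of the tensor product of the cuspidal support of $\pi_0$ with $\tau_0$. Block by block, the types in the two supports therefore differ by tame characters of the determinant. So they have the same invariants $N(\rho)$, and $r_\ell(\pi)=r_\ell(\pi_0)$.

Let $\rho$ be cuspidal on the KP cover, and let $\varphi_0\boxtimes S_l$ be the parameter of $\MC(\rho)$. By \cite[\S3]{Zou1}, the essentially square-integrable representation given by a segment of length $k$ on $\rho$ lifts to an unramified twist of $\varphi_0\boxtimes S_{kl}$, and the reducibility point of $\rho$ is $l/m$. Since $\MC$ is bijective, $l$ is the least integer for which $\varphi_0\boxtimes S_l$ is metic. That is, $l$ is the order of $\det\varphi_0$ on $\mu_m$.

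On the other hand, the reducibility point is $1/N(\rho)$ by \cite[\S\S6.3, 9.5]{Zou2}; see also \cite[\S4.1]{GWZ}. Thus $N(\rho)=m/l$. It follows that $\ell\mid N(\rho)$ exactly when $\ell\mid m$ and $\det\varphi_0$ is trivial on $\mu_\ell$. Hence $r_\ell(\pi_0)=r_\ell(\varphi_{\pi_0})$. This equals $r_\ell(\varphi)$, because $m$-th powers of characters are trivial on $\mu_m$. The claim is proved.

Now apply \eqref{E:kappa}. Since $b$ is even and $(\varpi,\varpi)^2=1$, the first factor is $\zeta^{b\det(v,v')}$. By Proposition \ref{P:Savin}, the second is $c_\pi(\chi_{bv},\chi_{bv'})=\zeta^{r_\ell(\varphi)b^2\det(v,v')/q}$. \qed

\begin{eg}\label{Ex}
Take $p\neq3$, $n=27$, $r=9$ and $(a,b)=(-8,2)$. Then $q=-18$, $m=3$ and $e=9$. The group $\wh F[3]$ is generated by $\chi_v^{bm}$ and $\chi_{v'}^{bm}$ with $v=(3,0)$ and $v'=(0,3)$.

For $\varphi=\bigoplus_{\eta\in\wh F[3]}\eta$ we have $\mca S_\phi=\wh F[3]$ and $r_3(\varphi)=9$. The exponent in Theorem \ref{T:C} is $0$, so $|\Pi_\phi|=9$.

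Next let $\varphi_0$ be induced from a tame character of the unramified cubic extension of $F$, whose restriction to the units has $3$-power order and is faithful on the $3$-power roots of unity. Then $\varphi_0$ is fixed by $\wh F[3]$, and $\det\varphi_0$ is non-trivial on $\mu_3$. For $\varphi=\varphi_0\boxtimes S_3$ we again have $\mca S_\phi=\wh F[3]$, but now $r_3(\varphi)=0$. The exponent is $18$, the pairing is non-degenerate, and $|\Pi_\phi|=1$.
\end{eg}

\section{Wavefront sets}\label{S:WF}

\subsection{Proof of Theorem \ref{T:D}}
The set $\WF^{\rm geo}(\sigma)$ consists of the maximal geometric nilpotent orbits that occur in the local character expansion of $\sigma$. The orbit $\mca O(\phi)$ is given by the restriction of $\phi$ to $\SL_2(\C)$. On the $j$-th factor, $d^{(n)}_{BV,G}$ sends a partition $(p_i)$ to the sum of the partitions $(m_j,\dots,m_j,p_i')$ of the $p_i$, where $0\leqslant p_i'<m_j$ \cite{GLLS}.

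Let $\sigma\subset\pi[\omega]$ with $\pi\in\Irr(\ol{G'})$. By hypothesis $p\nmid m_j$ for all $j$. So \cite[Theorem 6.2 and Corollary 6.4]{GWZ} apply to each factor of $\pi$, and give
$$\WF(\pi)=\{\mca O\},\qquad\mca O=d^{(n)}_{BV,G}\big(\mca O(\varphi_{\AZ(\pi)})\big).$$
The maximal orbits in a character expansion are the maximal orbits that support a degenerate Whittaker model \cite{MW,Var,Pat}. These models involve only unipotent subgroups, which lie in $G$. Moreover $\pi|_{\ol G}$ is a finite sum of $G'$-conjugates of $\sigma$. So a $G'$-orbit supports a model of $\pi$ exactly when one of the $G$-orbits in it supports a model of $\sigma$. The nilpotent $G'$-orbits are the geometric orbits, and hence $\WF^{\rm geo}(\sigma)=\{\mca O\}$.

Finally, parabolic induction and Jacquet functors commute with restriction to $\ol G$. So $\AZ(\sigma)$ is a constituent of $\AZ(\pi)|_{\ol G}$. By \eqref{E:def}, $\mca O(\phi_{\AZ(\sigma)})=\mca O(\varphi_{\AZ(\pi)})$. \qed

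\subsection{Some remarks}\label{S:rem}
Three points are not settled here.

First, when $p\mid n$, or when $b$ is odd and $\mu_{2n}\not\subset F$, the pairing $\kappa_\phi$ is given only by \eqref{E:kappa}, and we have not expressed it in terms of $\varphi$. This matters only when $\mca S_\phi$ is not cyclic. The analogous pairing for inner forms of $\SL_r$ was found by Hiraga and Saito \cite{HS} through endoscopy. We expect that the wild case needs a twisted form of the Flicker--Kazhdan identity.

Second, the bijection in Theorem \ref{T:B} depends on a base point of $\Pi_\phi$, and we have not singled one out.

Third, for groups other than $\GL_r$, the construction uses the embedding fixed in \S\ref{S:amb}. We have shown that the packets of relevant parameters are finite and non-empty, but we have not parametrized them by representations of the component group, which can be non-abelian.

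\end{document}
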